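\documentclass{amsart}

\usepackage{amssymb,amsfonts,amsmath,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prob}[theo]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Dic}{Dic}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[A Sharp Inequality for Invariant Curves]
{A Sharp Inequality for the Invariant Algebraic Curves of Plane Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cF$ be a foliation of degree $d$ on the complex projective plane. We prove a sharp inequality between the degrees $n_i$, the geometric genera $g_i$ and the local branches of any finite set of irreducible invariant curves. If the dicritical singularities of $\cF$ are non-degenerate, it reads $\sum_i\bigl((d-4)n_i+4-4g_i\bigr)\leq 3d^2$.

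Such a foliation therefore has at most $3d$ irreducible invariant curves of degree $\leq d/2$, and for $d\geq4$ at most $3d$ invariant rational curves. Both bounds are attained.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cF$ be a holomorphic foliation of degree $d\geq1$ on $\PP^2=\PP^2_\CC$. Two questions about its invariant algebraic curves go back to Darboux \cite{Dar78} and Poincar\'e \cite{Poi91}: how many of them can there be, and how large can their degrees be?

By the Darboux--Jouanolou theorem \cite{Jou79}, a foliation without a rational first integral has at most $\binom{d+1}{2}+2$ irreducible invariant curves. For lines the optimal bound is known, and it is linear: if $\cF$ has finitely many invariant lines, then it has at most $3d$ of them (see \cite{AGL98}, \cite{Per01}). The reason is that each invariant line lies in the inflection divisor of $\cF$, which has degree $3d$. For curves of degree $n$ the same argument uses the extactic divisors of \cite{Per01}, whose degrees grow like $n^4d$, and the constant $3$ is lost.

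\begin{prob}\label{prob:main}
Does the bound $3d$ extend from invariant lines to invariant curves of higher degree?
\end{prob}

On the second question, an invariant curve has degree at most $d+2$ if it is nodal (Cerveau and Lins Neto \cite{CL91}) or if it avoids the dicritical singularities (Carnicer \cite{Car94}). Lins Neto \cite{LN02} showed that no bound in terms of $d$ exists in general, even for non-degenerate singularities, so one also takes the genus into account. For a foliation with non-degenerate singularities and a rational first integral, Poincar\'e's computations in \cite{Poi91} give
\begin{equation}\label{eq:poincare}
(d-4)n\leq 4g-4,
\end{equation}
where $n$ and $g$ are the degree and the genus of a general leaf. Bounds for general leaves with arbitrary singularities were obtained by Pereira and Svaldi \cite{PS19}, Spicer and Svaldi \cite{SS23} and Vassiliadis \cite{Vas25}. For curves that do not move in a pencil, Pereira \cite{Per02} gave a bound which also involves the height of the foliation, and Xie and Zhao \cite{XZ26} treated foliations on surfaces of general type.

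In this paper we prove one inequality which bears on both questions. A singular point of $\cF$ is \emph{dicritical} if infinitely many invariant germs of curves pass through it, and $\Dic\cF$ denotes the set of these points. It is \emph{non-degenerate} if a local vector field defining $\cF$ has invertible linear part there. For an invariant curve $C$ and $p\in\Sing\cF$, let $b_p$ be the number of branches of $C$ at $p$. Let $Z_p\geq b_p$ be the sum of the vanishing orders of $\cF$ along these branches (see Definition~\ref{defn:Z}). Our main result has no hypothesis on the singularities.

\begin{theo}\label{theo:main}
Let $\cF$ be a foliation of degree $d\geq1$ on $\PP^2$. Let $C=C_1\cup\dots\cup C_k$ be a union of distinct irreducible invariant curves, where $C_i$ has degree $n_i$ and geometric genus $g_i$. Then
\begin{equation}\label{eq:main}
\sum_{i=1}^k\bigl((d-4)n_i+4-4g_i\bigr)\leq 3d^2+\sum_{p\in\Dic\cF}(Z_p-b_p).
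\end{equation}
In particular
\begin{equation}\label{eq:branches}
\sum_{p\in\Sing\cF}b_p\leq 3d^2+\sum_{i=1}^k(3n_i+2g_i-2).
\end{equation}
For every $d\geq2$ there is a pair $(\cF,C)$ for which both are equalities.
\end{theo}

At a non-degenerate point we have $Z_p=b_p$. This gives a positive answer to Problem~\ref{prob:main} in Poincar\'e's setting, with the non-dicritical singularities allowed to be arbitrary.

\begin{coro}\label{coro:count}
Assume that every dicritical singularity of $\cF$ is non-degenerate.
\begin{enumerate}
\item At most $3d$ irreducible invariant curves have degree $n$ and genus $g$ with $4g\leq(d-4)(n-1)$. This condition holds for all lines, for all curves of degree $n\leq d/2$, for all rational curves if $d\geq4$, and for all elliptic curves if $d\geq6$.
\item For $1\leq n\leq d/2$, the irreducible invariant curves of degree at most $n$ have total degree at most $3d^2/(d+2-2n)$.
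\end{enumerate}
\end{coro}

The theorem also extends \eqref{eq:poincare} to isolated algebraic leaves, with a bound that does not depend on the eigenvalues at the singular points.

\begin{coro}\label{coro:degree}
Assume that $d\geq5$ and that every dicritical singularity of $\cF$ is non-degenerate. Then an irreducible invariant curve of geometric genus $g$ has degree at most
\[
\frac{3d^2+4g-4}{d-4}.
\]
\end{coro}

The examples in \S\ref{sec:proof} show that the number $3d$, the range $n\leq d/2$ and the thresholds $d\geq4$ and $d\geq5$ cannot be improved. Our answer to Problem~\ref{prob:main} is not complete: Corollary~\ref{coro:count} does not cover curves with $4g>(d-4)(n-1)$, nor foliations with degenerate dicritical points. In particular we do not determine the optimal bound in the Darboux--Jouanolou theorem itself.

The proof runs as follows. In \S\ref{sec:orders} we attach an integer $\Psi$ to an invariant curve on any foliated surface, in such a way that on $\PP^2$ the inequality \eqref{eq:main} becomes $\Psi\leq0$. In \S\ref{sec:log} we prove $\Psi\leq0$ for normal crossing curves. The foliation then defines a line bundle of logarithmic $1$-forms, which by a theorem of Bogomolov cannot be big. The use of such forms in the Poincar\'e problem goes back to \cite{CL91} (see also \cite[Chapter~6]{Bru15}).

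The main new step is Proposition~\ref{prop:key}: one can resolve $C$ without decreasing $\Psi$, provided that every invariant exceptional curve is added to $C$ along the way.

\section{Vanishing Orders and the Numerical Invariant}\label{sec:orders}

We refer to \cite[Chapters~1 and~2]{Bru15} for the standard facts in this section. A foliation $\cF$ on a smooth projective surface $Y$ is given locally by vector fields $v=A\partial_x+B\partial_y$ with isolated zeros. We write $K_\cF$ for its canonical class and $N_\cF=K_\cF-K_Y$ for its normal class. At $p\in\Sing\cF$ let $\nu_p=\min\{\ord_pA,\ord_pB\}$ be the multiplicity and $\mu_p=I_p(A,B)$ the Milnor number, where $I_p$ is the local intersection number. Then
\begin{equation}\label{eq:mu}
\mu(\cF):=\sum_{p\in\Sing\cF}\mu_p=c_2(Y)+K_\cF\cdot N_\cF .
\end{equation}
If $Y=\PP^2$ and $H$ is the class of a line, then
\begin{equation}\label{eq:plane}
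K_\cF=(d-1)H,\qquad N_\cF=(d+2)H,\qquad \mu(\cF)=d^2+d+1.
\end{equation}

Let $\gamma$ be an invariant branch at $p\in\Sing\cF$, of multiplicity $m(\gamma)$, and let $t\mapsto\gamma(t)$ be its normalization. By invariance $v(\gamma(t))=h(t)\gamma'(t)$ for a nonzero meromorphic germ $h$. The \emph{vanishing order} of $\cF$ along $\gamma$ is
\[
Z(\gamma):=\ord h=\ord v(\gamma(t))-m(\gamma)+1 .
\]
Since $v(p)=0$ we have $\ord v(\gamma(t))\geq m(\gamma)$, with equality if the linear part of $v$ is invertible. Hence $Z(\gamma)\geq1$, and $Z(\gamma)=1$ when $p$ is non-degenerate.

\begin{defi}\label{defn:Z}
Let $C\subset Y$ be a reduced invariant curve and $p\in\Sing\cF$. Let $b_p$ be the number of branches of $C$ at $p$ and $Z_p$ the sum of their vanishing orders. Both are $0$ if $p\notin C$. We set
\[
w_p:=\begin{cases} b_p&\text{if $p$ is dicritical},\\ Z_p&\text{otherwise},\end{cases}
\qquad W:=\sum_{p\in\Sing\cF}w_p,\qquad Z:=\sum_{p\in\Sing\cF}Z_p .
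\]
\end{defi}

Thus $b_p\leq w_p\leq Z_p$, and the three numbers agree at non-degenerate points.

Let $C_1,\dots,C_k$ be the components of $C$ and $g_1,\dots,g_k$ their geometric genera. On the normalization of $C_i$, the local fields $v$ define a nonzero section of the tangent bundle twisted by $K_\cF$. Counting the zeros of these sections gives
\begin{equation}\label{eq:hopf}
K_\cF\cdot C=\sum_{i=1}^k(2g_i-2)+Z .
\end{equation}

\begin{defi}\label{defn:Psi}
We set
\[
\Psi(Y,\cF,C):=W+K_Y\cdot C-\sum_{i=1}^k(2g_i-2)+N_\cF^2-4\mu(\cF).
\]
\end{defi}

\begin{prop}\label{prop:plane}
In the situation of Theorem~\ref{theo:main},
\begin{align}
\Psi(\PP^2,\cF,C)&=W-\sum_{i=1}^k(3n_i+2g_i-2)-3d^2\label{eq:Psi1}\\
&=\sum_{i=1}^k\bigl((d-4)n_i+4-4g_i\bigr)-\sum_{p\in\Dic\cF}(Z_p-b_p)-3d^2 .\label{eq:Psi2}
\end{align}
\end{prop}

\begin{proof}
By \eqref{eq:plane} we have $N_\cF^2-4\mu(\cF)=(d+2)^2-4(d^2+d+1)=-3d^2$. Together with $K_{\PP^2}=-3H$ this gives \eqref{eq:Psi1}. By definition $W=Z-\sum_{p\in\Dic\cF}(Z_p-b_p)$, and by \eqref{eq:hopf} we have $Z=\sum_i\bigl((d-1)n_i+2-2g_i\bigr)$. Substituting into \eqref{eq:Psi1} gives \eqref{eq:Psi2}.
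\end{proof}

\section{Logarithmic Forms and the Normal Crossing Case}\label{sec:log}

The only global input is the following theorem of Bogomolov \cite{Bog79} (see \cite[Corollary~6.9]{EV92}). It rests on the fact that global logarithmic forms are closed.

\begin{theo}\label{theo:bogomolov}
Let $C$ be a simple normal crossing divisor on a smooth complex projective surface $Y$. If a line bundle $L$ admits a nonzero map $L\to\Omega^1_Y(\log C)$, then $L$ has Iitaka dimension at most $1$.
\end{theo}

\begin{prop}\label{prop:snc}
Let $C\subset Y$ be an invariant curve with simple normal crossings. Assume that $(C-N_\cF)\cdot H>0$ for some nef divisor $H$. Then $\Psi(Y,\cF,C)\leq0$.
\end{prop}

\begin{proof}
Set $L:=C-N_\cF$. Locally let $f$ be an equation of $C$ and let $\omega=B\,\mathrm{d}x-A\,\mathrm{d}y$ generate the conormal bundle of $\cF$. If $f=y$, then invariance means that $y$ divides $B$. If $f=xy$, then $x$ divides $A$ and $y$ divides $B$. In both cases $\omega/f$ is a logarithmic form. We thus get a nonzero map $\cO_Y(L)\to\Omega^1_Y(\log C)$, and $L$ is not big by Theorem~\ref{theo:bogomolov}.

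Since $L\cdot H>0$, we have $h^2(jL)=h^0(K_Y-jL)=0$ for $j\gg0$. If $L^2>0$, then Riemann--Roch would make $L$ big. Therefore
\begin{equation}\label{eq:L2}
L^2\leq0 .
\end{equation}

Each $C_i$ is smooth, so adjunction gives $K_Y\cdot C-\sum_i(2g_i-2)=-\sum_iC_i^2$. With \eqref{eq:hopf} this yields $N_\cF\cdot C=\sum_iC_i^2+Z$. Let $\delta$ be the number of nodes of $C$. Then $C^2=\sum_iC_i^2+2\delta$, and so
\[
L^2=N_\cF^2-\sum_iC_i^2-2Z+2\delta .
\]
Using $W\leq Z$ and \eqref{eq:L2} we obtain
\[
\Psi(Y,\cF,C)=L^2+W+2Z-2\delta-4\mu(\cF)\leq\sum_{p\in\Sing\cF}(3Z_p-2\delta_p-4\mu_p).
\]
Here $\delta_p=1$ if $p$ is a node of $C$ and $\delta_p=0$ otherwise. Note that every node of $C$ is a singular point of $\cF$.

We check that no term of this sum is positive. This is clear if $p\notin C$. If $C=\{y=0\}$ near $p$, then $v=A\partial_x+yB_1\partial_y$ and $Z_p=I_p(A,y)\leq\mu_p$. If $C=\{xy=0\}$ near $p$, then $v=xA_1\partial_x+yB_1\partial_y$, and
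\begin{gather*}
Z_p=2+I_p(A_1,y)+I_p(x,B_1),\\
\mu_p=1+I_p(A_1,y)+I_p(x,B_1)+I_p(A_1,B_1)\geq Z_p-1 .
\end{gather*}
Hence $3Z_p-2-4\mu_p\leq2-Z_p\leq0$.
\end{proof}

\section{Key Estimate: the Behaviour under Blow-ups}\label{sec:key}

Let $C\subset Y$ be a reduced invariant curve and let $p$ be a point of multiplicity $m\geq2$ on $C$. Then $p\in\Sing\cF$, and we write $\nu=\nu_p$. Let $\sigma\colon Y'\to Y$ be the blow-up of $p$. Denote by $E$ the exceptional curve, by $\cF'$ the induced foliation and by $\widetilde C$ the strict transform of $C$. We set
\[
(C',l):=\begin{cases}(\widetilde C+E,\ \nu)&\text{if $E$ is invariant},\\ (\widetilde C,\ \nu+1)&\text{if $E$ is not invariant}.\end{cases}
\]
In both cases $C'$ is a reduced invariant curve. We call $(Y',\cF',C')$ the \emph{transform} of $(Y,\cF,C)$ at $p$, and we put
\[
\Delta_p:=\Psi(Y',\cF',C')-\Psi(Y,\cF,C).
\]

\begin{lemm}\label{lemm:onestep}
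With this notation:
\begin{enumerate}
\item if $\nu\geq2$, then $\Delta_p\geq4$;
\item if $\nu=1$ and the linear part of $v$ at $p$ is not nilpotent, then $\Delta_p\geq0$;
\item if $\nu=1$ and the linear part is nilpotent, then $\Delta_p\geq-1$.
\end{enumerate}
\end{lemm}

\begin{proof}
The lift of $v$ to $Y'$ vanishes to order $l-1$ along $E$. Hence
\[
K_{\cF'}=\sigma^*K_\cF-(l-1)E,\qquad N_{\cF'}=\sigma^*N_\cF-lE,
\]
and the strict transform of a branch $\gamma$ of $C$ at $p$ has vanishing order
\begin{equation}\label{eq:Zdrop}
Z(\gamma)-(l-1)m(\gamma).
\end{equation}
By \eqref{eq:mu} we get $\mu(\cF')=\mu(\cF)+1-l(l-1)$. So the term $N_\cF^2-4\mu(\cF)$ of $\Psi$ changes by
\[
-l^2+4(l^2-l-1)=(l-2)(3l+2).
\]
Moreover $K_{Y'}\cdot\widetilde C=K_Y\cdot C+m$. If $E$ is added to the curve, it contributes $K_{Y'}\cdot E+2=1$ to the term $K_Y\cdot C-\sum_i(2g_i-2)$. Let $W'$ be the number $W$ of the transform. Then
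\begin{equation}\label{eq:Delta}
\Delta_p=(W'-W)+m+(l-2)(3l+2)+\begin{cases}1&\text{if $E$ is invariant},\\0&\text{otherwise}.\end{cases}
\end{equation}

When $E$ is invariant, \eqref{eq:hopf} and $K_{\cF'}\cdot E=\nu-1$ show that the vanishing orders of $\cF'$ along $E$ add up to $\nu+1$. In particular the number $s$ of singular points of $\cF'$ on $E$ is at least $1$. Every branch of $\widetilde C$ over $p$ passes through one of them, since only one invariant branch passes through a regular point. We now distinguish three cases.

\smallskip
\emph{Case 1: $p$ is not dicritical.} Then $E$ is invariant and no point of $E$ is dicritical. By \eqref{eq:Zdrop} we have $W'-W=\nu+1-(\nu-1)m$, so
\[
\Delta_p=(\nu-2)(3\nu+2-m)+\nu+2 .
\]
If $\nu=1$ this equals $m-2\geq0$. By a theorem of Camacho, Lins Neto and Sad \cite{CLS84}, the union of the invariant branches through a non-dicritical point has multiplicity at most $\nu+1$. Thus $m\leq\nu+1$, and $\Delta_p\geq\nu+2\geq4$ when $\nu\geq2$.

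\smallskip
\emph{Case 2: $E$ is not invariant.} Then $p$ is dicritical, so $W'-W\geq-b_p\geq-m$. Since $l=\nu+1$, we get
\[
\Delta_p\geq(\nu-1)(3\nu+5).
\]
The right side is $0$ for $\nu=1$ and at least $11$ for $\nu\geq2$.

\smallskip
\emph{Case 3: $p$ is dicritical and $E$ is invariant.} The curve $C'$ has $b_p+s$ branches at the singular points of $\cF'$ on $E$, and each contributes at least $1$ to $W'$. Since $w_p=b_p$, we have $W'-W\geq s$. Thus
\[
\Delta_p\geq s+m+1+(\nu-2)(3\nu+2).
\]
For $\nu\geq2$ the right side is at least $4$. For $\nu=1$ it equals $s+m-4\geq-1$, and it is negative only if $s=1$.

Suppose that $\nu=s=1$. The singular points on $E$ are the eigendirections of the linear part of $v$, which is therefore a nontrivial Jordan block. If its eigenvalue were nonzero, then by Poincar\'e's linearization theorem $\cF$ would be given by $(x+y)\partial_x+y\partial_y$ in suitable coordinates. The only invariant branch of this field through the origin is $\{y=0\}$, whereas $p$ is dicritical. So the linear part is nilpotent.
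\end{proof}

The possible loss at a nilpotent point is recovered at most two steps later.

\begin{prop}\label{prop:key}
For every reduced invariant curve $C\subset Y$ there is a finite sequence of transforms leading to a triple $(\overline Y,\overline\cF,\overline C)$ such that $\overline C$ has simple normal crossings and
\[
\Psi(Y,\cF,C)\leq\Psi(\overline Y,\overline\cF,\overline C).
\]
\end{prop}

\begin{proof}
As long as the current curve fails to have simple normal crossings at some point, we take the transform at that point. The current curve is contained in the reduced total transform of $C$, so the latter also fails to have simple normal crossings at each centre. By embedded resolution of curves the process stops. We must show that $\sum_p\Delta_p\geq0$, where $p$ runs over the centres.

Call a centre \emph{nilpotent} if the linear part of the vector field there is nilpotent and nonzero. Let $p_0$ be such a centre. Its exceptional curve $E_0$ is invariant and carries a single singular point $p_1$, which we call the successor of $p_0$. All branches of the strict transform over $p_0$ pass through $p_1$, and together they meet $E_0$ there with multiplicity at least $2$. Since $E_0$ is added to the curve, $p_1$ is again a centre.

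In suitable coordinates at $p_0$ we have $v=(y+A_2)\partial_x+B_2\partial_y$, with $A_2$ and $B_2$ of order at least $2$. In the chart $y=tx$ the point $p_1$ is the origin, and $v$ becomes
\[
\bigl(tx+A_2(x,tx)\bigr)\partial_x+\Bigl(-t^2+\frac{B_2(x,tx)-tA_2(x,tx)}{x}\Bigr)\partial_t .
\]
Its linear part is a multiple of $x\partial_t$. So either $\nu_{p_1}\geq2$, or $p_1$ is a nilpotent centre.

In the second case let $p_2$ be the successor of $p_1$. By the same computation the linear part at $p_2$ is nilpotent or zero. The strict transform of $E_0$ and the exceptional curve of $p_1$ are invariant and cross transversally at $p_2$. The linear part therefore has two independent eigenvectors, and so it vanishes. Thus $\nu_{p_2}\geq2$.

It follows that the nilpotent centres form disjoint chains of length at most $2$ under succession, and each chain is followed by a centre with $\nu\geq2$. Distinct centres have distinct successors. By Lemma~\ref{lemm:onestep}, a chain together with the centre following it contributes at least $-2+4>0$ to $\sum_p\Delta_p$, and every other centre contributes at least $0$.
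\end{proof}

\section{The Proof of Theorem~\ref{theo:main}}\label{sec:proof}

We first show that $\Psi(\PP^2,\cF,C)\leq0$. Suppose that $\deg C\leq d+2$. Since $4-4g_i\leq4n_i$ and $Z_p\geq b_p$, Equation~\eqref{eq:Psi2} gives
\[
\Psi(\PP^2,\cF,C)\leq d\deg C-3d^2\leq d(d+2)-3d^2\leq0 .
\]

Suppose now that $\deg C>d+2$. Let $(\overline Y,\overline\cF,\overline C)$ be given by Proposition~\ref{prop:key}, and let $\pi\colon\overline Y\to\PP^2$ be the composition of the blow-ups. The divisor $\overline C-N_{\overline\cF}$ differs from $\pi^*(C-N_\cF)$ by an exceptional divisor. Hence
\[
(\overline C-N_{\overline\cF})\cdot\pi^*H=\deg C-d-2>0 .
\]
As $\pi^*H$ is nef, Proposition~\ref{prop:snc} applies, and
\[
\Psi(\PP^2,\cF,C)\leq\Psi(\overline Y,\overline\cF,\overline C)\leq0 .
\]

Inequality~\eqref{eq:main} now follows from \eqref{eq:Psi2}. Inequality~\eqref{eq:branches} follows from \eqref{eq:Psi1} and $b_p\leq w_p$. Equality is attained in Example~\ref{exam:fermat} below. This proves Theorem~\ref{theo:main}.

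\begin{proof}[Proof of Corollaries~\ref{coro:count} and~\ref{coro:degree}]
Set $\phi_i:=(d-4)n_i+4-4g_i$. By hypothesis $Z_p=b_p$ at all dicritical points, so $\sum_i\phi_i\leq3d^2$ for every finite set of irreducible invariant curves. The case of a single curve is Corollary~\ref{coro:degree}.

The condition $4g_i\leq(d-4)(n_i-1)$ is equivalent to $\phi_i\geq d$, so at most $3d$ curves satisfy it. It holds for lines, and for rational curves when $d\geq4$. It holds for elliptic curves when $d\geq6$, because these have degree at least $3$. The genus formula gives $4g_i\leq2(n_i-1)(n_i-2)$, so it also holds when $n_i\leq d/2$. This proves Corollary~\ref{coro:count}(1).

The same genus bound gives $\phi_i\geq n_i(d+2-2n_i)\geq n_i(d+2-2n)$ whenever $n_i\leq n$. Summing over these curves proves Corollary~\ref{coro:count}(2).
\end{proof}

If such a foliation has a rational first integral, we may apply $\sum_i\phi_i\leq3d^2$ to arbitrarily many general leaves. This recovers Poincar\'e's inequality \eqref{eq:poincare}.

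It remains to give the examples announced in the introduction.

\begin{exam}\label{exam:fermat}
For $d\geq2$, the Fermat foliation $(x^d-x)\partial_x+(y^d-y)\partial_y$ has degree $d$. It has $d^2$ singular points in $\CC^2$ and $d+1$ at infinity, so by \eqref{eq:plane} all of them are non-degenerate. The $3d$ lines
\[
xyz\,(x^{d-1}-y^{d-1})(y^{d-1}-z^{d-1})(z^{d-1}-x^{d-1})=0
\]
are invariant. For their union $\Psi=0$, so \eqref{eq:main} and \eqref{eq:branches} are equalities, and the bound $3d$ is attained.

For $d=3$ the first integral $(1-x^{-2})/(1-y^{-2})$ becomes a pencil of conics under $(x,y)\mapsto(1/x,1/y)$. There are then infinitely many invariant rational curves. So the assumption $d\geq4$ in Corollary~\ref{coro:count} is necessary.
\end{exam}

\begin{exam}
A general pencil of curves of degree $n\geq3$ defines a foliation of degree $d=2n-2$ with non-degenerate singularities. It has infinitely many irreducible invariant curves of degree $d/2+1$, so the range $n\leq d/2$ cannot be enlarged when $d$ is even. The pencil has $3(n-1)^2$ singular members, each irreducible with one node. Each contributes $4$ to the left side of \eqref{eq:main}. Their union therefore gives another case of equality, since $12(n-1)^2=3d^2$.
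\end{exam}

\begin{exam}
Lins Neto \cite{LN02} constructed foliations of degree $4$ with non-degenerate singularities whose general leaves are elliptic curves of arbitrarily large degree. Hence Corollary~\ref{coro:degree} has no analogue for $d=4$.

Finally, the field $\partial_x+(d+1)x^d\partial_y$ defines a foliation of degree $d$ which leaves all the rational curves $y=x^{d+1}+c$ invariant. For $d\geq4$ each of them contributes a positive amount to the left side of \eqref{eq:main}. So the last sum in \eqref{eq:main} cannot be omitted when there are degenerate dicritical points.
\end{exam}

\end{document}
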